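\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\per}{\operatorname{per}}

\title{Cusp excursions and the mass of eigenfunctions\\ on hyperbolic surfaces of finite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the $L^2$ eigenfunctions of a hyperbolic surface of finite area can disappear into the cusps at high energy. We prove that they cannot: a universal proportion of their mass stays in a fixed compact set. No arithmetic assumption is made and no Hecke operators are used. The main step is an uncertainty principle for the endpoints of geodesics which spend almost all of their time in horoballs. These sets have the critical dimension $1/2$ and are not uniformly porous, and we obtain cancellation from the parabolic orbits which destroy their porosity.
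\end{abstract}

\section{Introduction}

\subsection{Cusp forms and escape of mass}

Let $\Hy$ be the upper half-plane and let $\Gamma<\mathrm{PSL}(2,\R)$ be a torsion-free lattice which is not cocompact. Then $M=\Gamma\backslash\Hy$ is a hyperbolic surface of finite area with at least one cusp. Given a parabolic fixed point $p$, choose an isometry $g$ with $g(\infty)=p$ which conjugates $z\mapsto z+1$ to a generator of the stabiliser of $p$. The \emph{standard horoballs} $H_p=g\{\mathrm{Im}\,z>1\}$ are pairwise disjoint. The \emph{depth} of $z\in\Hy$ is
\[
\rho(z)=\log\mathrm{Im}\,g^{-1}(z)\quad\text{if } z\in H_p,
\]
and $\rho(z)=0$ if $z$ lies in no standard horoball. This function is $\Gamma$-invariant and $1$-Lipschitz, and $M_h=\{\rho\leq\log h\}$ is a compact subset of $M$ for every $h\geq1$.

Let $\Delta\geq0$ be the Laplacian on $M$. An $L^2$ eigenfunction $u$ with eigenvalue $1/4+T^2$, $T>0$, is a \emph{Maass cusp form}: its average over each closed horocycle around a cusp vanishes, see \cite{Iw}. If $\|u\|=1$, then $|u|^2\,d\mathrm{vol}$ is a probability measure. The weak limits of such measures as $T\to\infty$ are called \emph{quantum limits}. The quantum unique ergodicity conjecture, which goes back to Rudnick and Sarnak \cite{RS}, predicts that normalised area is the only one. Since $M$ is not compact, a more basic question comes first.
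\begin{center}
\emph{Can a quantum limit be the zero measure?}
\end{center}

For joint eigenfunctions of the Hecke operators on congruence surfaces, Lindenstrauss \cite{Li} proved that quantum limits are multiples of area, leaving open whether the multiple could be less than one, or even zero. Soundararajan \cite{So} then showed that no mass is lost on the modular surface. His argument and its extensions, such as \cite{Za}, rest on the Hecke relations between Fourier coefficients. Zelditch's quantum ergodicity theorem \cite{Ze} holds on every $M$, but it is a statement about averages over the spectrum. We know of no earlier result which excludes the total loss of mass without Hecke operators.

The two main theorems about individual eigenfunctions on compact surfaces both stop short of this problem. Anantharaman \cite{An} and Anantharaman and Nonnenmacher \cite{AN} proved that microlocal quantum limits have entropy at least $1/2$. However, $1/2$ is exactly the entropy at which invariant measures can lose all of their mass in a cusp, see \cite{ELMV}. Dyatlov and Jin \cite{DJ} proved that quantum limits have full support. They used the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}, which requires porosity, and the sets arising here are not uniformly porous.

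\subsection{Horoballs, porosity and uncertainty principles}

The way in which cusps destroy porosity was analysed by Fraser \cite{Fr}, building on \cite{SV,SU}, in his computation of the Assouad dimension of geometrically finite Kleinian limit sets. His argument has two parts. First, moving a parabolic point to infinity reveals a lattice inside the limit set, which makes the set look full at certain scales. Second, if boundary points are sorted by the depth their geodesic rays reach at prescribed times, then the deep points are trapped in the shadows of shrunken horoballs, where they can be counted.

We apply both ideas to the endpoints of rays with a prescribed depth at \emph{every} time. While the rays climb into a horoball, their endpoints look like a single point. While they descend, the endpoints look like a M\"obius image of $\mathbb{Z}$. So counting gives dimension $1/2$, at which the volume bound in the uncertainty principle gains nothing. The gain comes from the fact that this image of $\mathbb{Z}$ is curved, which produces cancellation in exponential sums.

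Several other ingredients have precedents. The decomposition of a propagator into words, tested on plane waves, comes from \cite{An,AN}, and its combination with an uncertainty principle comes from \cite{DJ}. Improvements on the volume bound near dimension $1/2$ were obtained for convex cocompact limit sets by Dyatlov and Zahl \cite{DZ} and by Cohen and Dyatlov \cite{CD}. Lemma \ref{scales} is a version of the submultiplicativity in \cite{DJ0}, proved in the manner of the butterfly algorithm \cite{CDY}. Where \cite{DJ} uses a pseudodifferential calculus to avoid losing a logarithm, we use Hadamard's three circles theorem.

\section{Results}

Throughout, $M$ is a non-compact hyperbolic surface of finite area, as above. Our main result answers the question in the introduction.

\begin{thm}\label{main}
There is an absolute constant $h_0>1$ with the following property. For every $M$ there exists $T_0$ such that, if $u\in L^2(M)$ and $\Delta u=(1/4+T^2)u$ with $T\geq T_0$, then
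\[
\|u\|_{L^2(M_{h_0})}\ \geq\ 10^{-8}\,\|u\|_{L^2(M)}.
\]
\end{thm}

It follows from an estimate which also applies to approximate eigenfunctions.

\begin{thm}\label{quasi}
There are absolute constants $h_0,C>1$ such that, for every $M$, all sufficiently large $T$ (depending on $M$), and all $u$ in the domain of $\Delta$,
\[
\|u\|\ \leq\ 2\cdot10^7\,\|u\|_{L^2(M_{h_0})}+C\log T\left(\|u\|_{L^2(M\setminus M_T)}+\frac{\|(\Delta-1/4-T^2)u\|}{T}\right).
\]
\end{thm}

We prove both theorems in Section \ref{massproof}. To state the uncertainty principle behind them, put
\[
\alpha=10^{-5},\qquad S=\log T,
\]
and write $d_p$ for the Euclidean radius of $H_p$ when $p\neq\infty$. An \emph{$R$-schedule} is a list of triples $a_i<m_i\leq b_i$, $1\leq i\leq k$, such that:
\begin{enumerate}
\item the intervals $(a_i,b_i)$ are disjoint subsets of $[0,S]$, listed from left to right, and the remaining \emph{free time} in $[0,S]$ has measure at most $\alpha S$;
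\item $\ell_i:=m_i-a_i\geq R$ for all $i$, $\ b_i-m_i=\ell_i$ for $i<k$, and $b_k-m_k\leq\ell_k$.
\end{enumerate}
A point $x\in\R$ \emph{follows} the schedule with \emph{tolerance} $Q$ if for each $i$ there is a parabolic fixed point $p\in\R$ with
\begin{equation}\label{follow}
|\log d_p+a_i|\leq Q,\qquad |x-p|\leq e^{Q-m_i},\qquad\text{and, if } i<k,\quad |x-p|\geq e^{-Q-m_i}.
\end{equation}
Thus the ray $t\mapsto x+ie^{-t}$ enters $H_p$ near time $a_i$, is deepest near time $m_i$, and leaves near time $b_i$. The last excursion may be unfinished.

\begin{thm}\label{fup}
For every $Q\geq1$ there exist $R_0$ and $C$, depending only on $Q$, such that the following holds for all $R\geq R_0$. Let $X,Y\subseteq[-Q,Q]$ be Borel sets at distance at least $1/Q$. Suppose that all points of $X$ follow one $R$-schedule and all points of $Y$ follow another, with tolerance $Q$. If $\ell_i\leq0.41S$ throughout the schedule of $X$, then for all $f\in L^2(Y)$,
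\[
\left\|\int_Y|x-y|^{2iT}f(y)\,dy\right\|_{L^2(X)}\ \leq\ C\,T^{-1/2-\alpha/4}\,\|f\|_{L^2(Y)}.
\]
\end{thm}

We prove Theorem \ref{fup} in Section \ref{fupproof}. The bound $CT^{-1/2}$ holds for arbitrary $X$ and $Y$, so the content lies in the extra power. We have not tried to optimise any of the constants.

\subsection{Applications and observations}

\textbf{Quantum limits:} Since $M_{h_0}$ is compact, Theorem \ref{main} has the following consequence.

\begin{cor}
Every quantum limit on a hyperbolic surface of finite area has total mass at least $10^{-16}$.
\end{cor}

We do not prove that the mass equals one, which is the stronger conclusion that Soundararajan obtained for Hecke eigenforms.

\textbf{Orbifolds:} A lattice with torsion has a torsion-free subgroup of finite index, and eigenfunctions lift to the corresponding cover. So the corollary holds for all lattices in $\mathrm{PSL}(2,\R)$.

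\textbf{Sharpness:} The factor $\log T$ in front of the last term in Theorem \ref{quasi} has the right order. To see this, take $u=y^{1/2+iT}\phi(\log y/\log T)$ in a cusp, where $\phi\in C_c^\infty(1/3,2/3)$. Some restriction on $\ell_i$ is also needed in Theorem \ref{fup}. Intervals of length $cT^{-1/2}$ centred at two parabolic points follow the schedule $(0,S/2,S)$, and for small $c$ they attain the trivial bound. Such long excursions are treated by a different argument in Section \ref{tall}.

\subsection{Examples}

Generic surfaces are expected to have few cusp forms \cite{PS}, but many non-arithmetic surfaces have infinitely many. An ideal hyperbolic polygon has discrete Dirichlet spectrum, and its Dirichlet eigenfunctions extend by odd reflection to cusp forms on its double. Theorem \ref{main} therefore shows that they cannot concentrate entirely at the vertices. It applies in the same way to the odd Maass forms of all cofinite Hecke triangle groups. On the modular surface it covers every cusp form, whether or not it is a Hecke eigenform.

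\section{Notation and preliminary results}

We write $A\lesssim B$ if $A\leq CB$ for a constant $C$, and $A\approx B$ if $A\lesssim B\lesssim A$. In this section and the next, implied constants depend only on $Q$. In particular, they do not depend on $R$, $T$ or $\Gamma$, and we may take $R$ large compared with them. The Lebesgue measure of $E\subseteq\R$ is denoted by $|E|$.

Since the standard horoballs are disjoint, distinct parabolic points satisfy
\begin{equation}\label{sep}
|p-q|^2\ \geq\ 4d_pd_q.
\end{equation}
Inside a horoball, the depth along a unit speed geodesic has the form $\mathrm{const}-\log\cosh(t-m)$, or is linear with slope $\pm1$ if the geodesic ends at the base point. In particular, if $x+ie^{-t}\in H_p$, then
\begin{equation}\label{tent}
\rho(x+ie^{-t})=\min\{t-a,\ 2m-a-t\}+O(1),\qquad a=-\log d_p,\quad m=-\log|x-p|.
\end{equation}

The first lemma is our form of the horoball counting in \cite{Fr}.

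\begin{lma}[Ascent lemma]\label{ascent}
Let $[a_i,m_i]\subseteq[0,\infty)$ be non-overlapping intervals of length at least $R$, with union $\cA$. Let $Z\subseteq\R$, and suppose that for every $x\in Z$ and every $i$ there is a parabolic point $p$ with $d_p\geq e^{-Q-a_i}$ and $|x-p|\leq e^{Q-m_i}$. If $R$ is large and $0\leq t\leq t'$, then every $e^{-t'}$-separated set $Z'\subseteq Z$ of diameter at most $e^{-t}$ satisfies
\[
\#Z'\ \lesssim\ \exp\big(|[t,t']\setminus\cA|+\alpha(t'-t)/2\big).
\]
\end{lma}

\begin{proof}
Suppose $[\tau,\tau']\subseteq[a_i,m_i]$, and consider a subset of $Z$ of diameter at most $e^{-\tau}$. The associated points $p$ lie in an interval of length $\lesssim e^{-a_i}$, so by (\ref{sep}) there are $\lesssim1$ of them. Hence the subset is covered by $\lesssim1$ intervals of length $e^{-\tau'}$. For arbitrary $\tau\leq\tau'$, it is covered by $\lesssim e^{\tau'-\tau}$ such intervals. Now cut $[t,t']$ at the points $a_i$ and $m_i$, and multiply these bounds over the resulting pieces, of which there are at most $2(t'-t)/R+5$.
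\end{proof}

For a schedule, the set $\cA=\bigcup_i[a_i,m_i]$ of \emph{ascents} has measure at least $(1-\alpha)S/2$. Applying the lemma with $[t,t']=[0,S]$, we see that a set $X\subseteq[-Q,Q]$ whose points follow one schedule satisfies
\begin{equation}\label{volume}
|X|\ \lesssim\ T^{-1/2+\alpha}.
\end{equation}

We will need the classical estimates of Kusmin, Landau and van der Corput, see \cite[Chapter 2]{GK}.

\begin{lma}[Derivative tests]\label{vdc}
Let $\phi$ be a smooth real function on an interval $I$ of length $\lesssim N$, where $N\geq1$, and let $\Sigma=\big|\sum_{n\in I\cap\mathbb{Z}}e^{2\pi i\phi(n)}\big|$.
\begin{enumerate}
\item If $\phi'$ is monotone and $\lambda\leq|\phi'|\leq1/2$, then $\Sigma\lesssim\lambda^{-1}$.
\item If $|\phi''|\approx\lambda$, then $\Sigma\lesssim N\lambda^{1/2}+\lambda^{-1/2}$.
\item If $|\phi'''|\approx\lambda$, then $\Sigma\lesssim N\lambda^{1/6}+N^{1/2}\lambda^{-1/6}$.
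\end{enumerate}
\end{lma}

Finally, we record two elementary devices. If $Z$ is $\delta$-separated and $Z(\delta)$ is its $\delta$-neighbourhood, then
\begin{equation}\label{sobolev}
\sum_{x\in Z}|F(x)|^2\ \lesssim\ \delta^{-1}\int_{Z(\delta)}\big(|F|^2+\delta^2|F'|^2\big).
\end{equation}
Also, a function $G(u,v)$ with $C^4$ norm at most $B$, supported in a fixed square, has a Fourier series with coefficients $\lesssim B(1+k^2)^{-1}(1+l^2)^{-1}$. Therefore, at the cost of a factor $\lesssim B$, such a function in the kernel of an operator can be replaced by a product of unimodular functions of $u$ and of $v$. We call this \emph{separating variables}.

\section{The uncertainty principle: proof of Theorem \ref{fup}}\label{fupproof}

After cutting $X$ and $Y$ into $\lesssim1$ pieces, we may assume that they lie in intervals of length $1/(10Q)$ which are at least $1/(2Q)$ apart. Let $K(x,y)=|x-y|^{2iT}$. For $0\leq t\leq t'\leq S$, a \emph{$(t,t')$-pair} consists of
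\begin{itemize}
\item an $e^{-t'}$-separated set $X'\subseteq X$ of diameter at most $e^{-t}$, and
\item an $e^{t-S}$-separated set $Y'\subseteq Y$ of diameter at most $e^{t'-S}$.
\end{itemize}
So time $t$ for $X$ is matched with time $S-t$ for $Y$. Define
\[
\cN(t,t')=e^{t-t'}\sup\big\|\big(K(x,y)\big)_{x\in X',\,y\in Y'}\big\|_{\ell^2\to\ell^2}^2,
\]
where the supremum is over all $(t,t')$-pairs. Writing integrals as averages of sums over translates of $T^{-1}\mathbb{Z}$ shows that the operator in Theorem \ref{fup} has norm at most $T^{-1/2}\cN(0,S)^{1/2}$. It therefore suffices to prove
\begin{equation}\label{goal}
\cN(0,S)\ \lesssim\ T^{-\alpha/2}.
\end{equation}

\subsection{Passing between scales}

\begin{lma}\label{scales}
For $t\leq t'\leq t''$ we have $\cN(t,t')\lesssim1$ and $\cN(t,t'')\lesssim\cN(t,t')\,\cN(t',t'')$.
\end{lma}

\begin{proof}
Take a $(t,t')$-pair, fix $y_0\in Y'$, and let $F(x)=\sum_yc_yK(x,y)/K(x,y_0)$. Then $e^{-t'}F'$ is a sum of the same kind with the extra factors $2iTe^{-t'}\big((x-y)^{-1}-(x-y_0)^{-1}\big)$, all of whose derivatives are bounded. Let $\chi$ be a smooth bump of width $\approx e^{-t}$ around $X'$, supported away from $Y$. Two integrations by parts give
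\[
\Big|\int\chi(x)K(x,y)\overline{K(x,y')}\,dx\Big|\ \lesssim\ e^{-t}\big(1+Te^{-t}|y-y'|\big)^{-2},
\]
and the same holds with the extra factors included. Schur's test and (\ref{sobolev}), with $\delta\approx e^{-t'}$, prove the first claim.

Now take a $(t,t'')$-pair. Partition the line into intervals $I$ of length $e^{-t'}$, and also into intervals $J$ of length $e^{t'-S}$. Choose $x_I\in X'\cap I$ and $y_J\in Y'\cap J$ whenever possible. For $x\in I$ and $y\in J$,
\[
K(x,y)=K(x,y_J)\,K(x_I,y)\,\overline{K(x_I,y_J)}\ \exp\Big(2iT\int_{x_I}^x\!\int_{y_J}^y\frac{dy'\,dx'}{(x'-y')^2}\Big).
\]
The last factor has uniformly bounded derivatives in the variables $u=e^{t'}(x-x_I)$ and $v=e^{S-t'}(y-y_J)$. After separating variables, we may replace it by $\gamma_{IJ}\phi_1(u)\phi_2(v)$, where $|\gamma_{IJ}|\leq1$ and $\phi_1,\phi_2$ are unimodular and independent of $I,J$. Put
\[
B_{IJ}=\sum_{y\in Y'\cap J}K(x_I,y)\phi_2(v)c_y.
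\]
The sets $\{x_I\}$ and $\{y_J\}$ each split into two sets separated by $e^{-t'}$ and $e^{t'-S}$, respectively. Hence for each $I$,
\[
\sum_{x\in X'\cap I}\Big|\sum_JK(x,y_J)\overline{K(x_I,y_J)}\gamma_{IJ}B_{IJ}\Big|^2\ \lesssim\ e^{t''-t'}\cN(t',t'')\sum_J|B_{IJ}|^2,
\]
and for each $J$,
\[
\sum_I|B_{IJ}|^2\ \lesssim\ e^{t'-t}\cN(t,t')\sum_{y\in Y'\cap J}|c_y|^2.
\]
Summing gives the second claim.
\end{proof}

\subsection{Leaving a horoball}

From now on, $(a_i,m_i,b_i)$ denotes the schedule of $X$ and $\cA$ its set of ascents. Let $\cA'$ be the image under $t\mapsto S-t$ of the set of ascents of $Y$.

\begin{lma}[Exit lemma]\label{exit}
Let $i<k$, write $(m,b,\ell)=(m_i,b_i,\ell_i)$, and put $s=\ell/10$. Suppose that $b+s\leq S$,
\[
|[m,b]\setminus\cA'|\leq\ell/10\qquad\text{and}\qquad|[b,b+s]\cap\cA|\geq0.35\,s.
\]
Then $\cN(m,b+s)\lesssim\ell e^{-s/3}$.
\end{lma}

\begin{proof}
Take an $(m,b+s)$-pair and let $N=e^\ell$. Lemma \ref{ascent} gives
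\begin{equation}\label{fewY}
\#Y'\ \lesssim\ e^{s+\ell/5}.
\end{equation}
Since $R$ is large, (\ref{sep}) shows that all $x\in X'$ have the same point $p$ in (\ref{follow}) for the index $i$. Its radius satisfies $d_p\approx e^{\ell-m}$.

\emph{Moving $p$ to infinity.} Write $x=g(v)=p-2d_p/v$. The map $g$ takes $\{\mathrm{Im}\,v>1\}$ to $H_p$, so the standard horoballs of $g^{-1}\Gamma g$ are permuted by $v\mapsto v+1$. The points $v\in g^{-1}(X')$ satisfy $|v|\approx N$ and are separated by $\gtrsim e^{-s}$.

Let $j>i$, and let $q$ be the parabolic point associated with $x$ and $j$. We have $|(g^{-1})'|\approx e^{b}$ between $x$ and $q$. So the horoball at $g^{-1}(q)$ has radius $\approx e^{b-a_j}$, and $|v-g^{-1}(q)|\lesssim e^{b-m_j}$. Thus $v$ satisfies the hypothesis of Lemma \ref{ascent} for the group $g^{-1}\Gamma g$ and the intervals $[a_j-b,m_j-b]$, $j>i$, with a tolerance depending only on $Q$.

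The set of \emph{all} real numbers satisfying this hypothesis is $1$-periodic. Let $Z$ be the part of its $e^{-s}$-neighbourhood lying in $[0,1]$. Lemma \ref{ascent}, applied on $[0,s]$, gives
\begin{equation}\label{thinZ}
|Z|\ \lesssim\ e^{-s/3}.
\end{equation}

For $y\in Y'$, put $\tilde y=2d_p/(p-y)$. Then $|\tilde y|\lesssim1$ and $|\tilde y-\tilde y'|\approx d_p|y-y'|$. Moreover, $K(g(v),y)$ equals $|v-\tilde y|^{2iT}$ times unimodular functions of $v$ and of $y$. Fix $y_0\in Y'$ and let
\[
F(v)=\sum_{y\in Y'}c_y\Big|\frac{v-\tilde y}{v-\tilde y_0}\Big|^{2iT}.
\]
By (\ref{sobolev}) and periodicity,
\begin{equation}\label{periodic}
\sum_{v\in g^{-1}(X')}|F(v)|^2\ \lesssim\ e^{s}\int_Z\ \sum_{|n|\approx N}\Big(|F(n+z)|^2+|e^{-s}F'(n+z)|^2\Big)\,dz.
\end{equation}

\emph{Summing over the parabolic orbit.} Fix $z$ and distinct $y,y'\in Y'$. Put $\kappa=e^{S-m}|y-y'|$, so that $1\leq\kappa\leq e^{\ell+s}$. On each of the two intervals where $|v|\approx N$, the phase
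\[
\phi(v)=\frac T\pi\log\Big|\frac{v-\tilde y}{v-\tilde y'}\Big|
\]
has monotone derivative, $|\phi'|\approx\kappa/N$ and $|\phi''|\approx\kappa/N^2$. We use Lemma \ref{vdc}(1) when $\kappa/N$ is below a small constant, and Lemma \ref{vdc}(2) otherwise. This shows that, over any subinterval,
\[
\Big|\sum_ne^{2\pi i\phi(n+z)}\Big|\ \lesssim\ N/\kappa+e^{(\ell+s)/2}.
\]
The function $e^{-s}F'$ has the same form as $F$, with extra factors which are bounded and have bounded variation on $|v|\approx N$. So, by partial summation, the same bound holds for the corresponding sums.

Since $Y'$ is $e^{m-S}$-separated, (\ref{fewY}) shows that each row of the resulting Gram matrices has absolute sum
\[
\lesssim\ N\ell+e^{s+\ell/5}e^{(\ell+s)/2}\ \lesssim\ N\ell.
\]
By Schur's test, the integrand in (\ref{periodic}) is $\lesssim N\ell\sum|c_y|^2$. Together with (\ref{thinZ}), this yields $\cN(m,b+s)\lesssim e^{-\ell-s}\cdot e^s\cdot e^{-s/3}N\ell=\ell e^{-s/3}$.
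\end{proof}

\subsection{Choosing the scales}

We now prove (\ref{goal}). Suppose first that $|\cA\cap\cA'|\geq\alpha S$. This intersection is a union of at most $2S/R$ intervals. On each of them, say $[t,t']$, we bound the squared norm of a matrix by its number of entries. Lemma \ref{ascent} then gives $\cN(t,t')\lesssim e^{-(1-\alpha)(t'-t)}$. By Lemma \ref{scales}, for some $C\lesssim1$,
\[
\cN(0,S)\ \leq\ C^{1+S/R}\,e^{-(1-\alpha)\alpha S},
\]
which proves (\ref{goal}) when $R$ is large.

Now suppose that $|\cA\cap\cA'|<\alpha S$. Both sets have measure at least $(1-\alpha)S/2$, so $[0,S]\setminus(\cA\cup\cA')$ has measure at most $2\alpha S$. Let $\mathcal B$ be the union of this set with the free time of $X$. Then $|\mathcal B|\leq3\alpha S$.

Consider the indices $i$ with $a_i\leq0.08S$. They satisfy $b_i\leq0.9S$, because $\ell_i\leq0.41S$, and hence $i<k$. Their intervals $(a_i,b_i)$ cover all but $\alpha S$ of $[0,0.08S]$. So the intervals
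\[
J_i=[m_i,\ b_i+\ell_i/10]\subseteq[0,S]
\]
have a union of measure at least $0.03S$. By the Vitali covering lemma, some disjoint subfamily has total length at least $0.01S$. Discard those $J_i$ with $|J_i\cap\mathcal B|>|J_i|/50$. Their total length is at most $150\alpha S$, so the remaining intervals have total length at least $S/200$.

Each remaining interval satisfies the hypotheses of Lemma \ref{exit}. Indeed, $|J_i\cap\mathcal B|\leq0.022\,\ell_i$. The first hypothesis follows because $(m_i,b_i)$ is disjoint from $\cA$. For the second, at least $78\%$ of $[b_i,b_i+\ell_i/10]$ is not free time. At least half of this portion belongs to $\cA$, since every descent there is preceded, within the same interval, by an ascent which is at least as long.

We apply Lemma \ref{exit} on these intervals, and Lemma \ref{scales} on the gaps and to the product. As $\ell_i\geq R$, the constants are absorbed and
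\[
\cN(0,S)\ \lesssim\ \prod_ie^{-\ell_i/40}\ =\ \prod_ie^{-|J_i|/44}\ \leq\ T^{-1/8800}.
\]
This proves (\ref{goal}), and with it Theorem \ref{fup}. \qed

\section{The mass of eigenfunctions: proof of Theorems \ref{main} and \ref{quasi}}\label{massproof}

In this section $T$ is large, and we fix
\[
L=10^8,\qquad\eps=\alpha/100,\qquad n=\lceil10S/L\rceil,\qquad n_0=\lfloor(1-\alpha/4)S/L\rfloor.
\]
Implied constants may now depend on $M$ and on the number of derivatives taken. A quantity is \emph{negligible} if it is $O(T^{-N})$ for every $N$. We identify functions on $M$ with their lifts to $\Hy$, and write $\per\psi=\sum_{\gamma\in\Gamma}\psi\circ\gamma$.

\subsection{An averaging operator and its words}

Fix $\sigma\in C_c^\infty(-1,1)$ with $\sigma\geq0$ and $\int\sigma=1$. Consider the integral operator on $\Hy$ with kernel $\mathsf k(d(z,z'))$, where $d$ is the hyperbolic metric and
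\[
\mathsf k(t)=\Big(\frac{T}{2\pi\sinh t}\Big)^{1/2}e^{i(Tt-\pi/4)}\,S\,\sigma\big(S(t-L)\big).
\]
It commutes with isometries. On both $L^2(\Hy)$ and $L^2(M)$, it acts at the spectral value $1/4+r^2$ as multiplication by the Selberg transform
\[
\omega(r)=2\pi\int\mathsf k(t)\varphi_r(t)\sinh t\,dt,
\]
where $\varphi_r$ is the spherical function and $r\in[0,\infty)\cup i[0,1/2]$; see \cite{Iw}. For $r\geq1$ and $|t-L|\leq1$, the Harish-Chandra expansion \cite{He} gives
\[
\varphi_r(t)=(2\pi r\sinh t)^{-1/2}\sum_\pm e^{\pm i(rt-\pi/4)}\big(1+\beta_\pm(r,t)\big),
\]
where $\beta_\pm$ and all of its $t$-derivatives are $O(1/r)$. For $|r|\leq1$, the derivatives of $\varphi_r$ are bounded. Integration by parts now shows that
\begin{equation}\label{decay}
|\omega(r)|\ \lesssim_N\ (1+|r-T|/S)^{-N}.
\end{equation}
For $|r-T|\leq T^{1/2}$ we also have $\omega(r)=\int e^{i(T-r)t}S\sigma(S(t-L))\,dt+O(T^{-1/2})$.

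Hence $\sup|\omega|=1+O(T^{-1/2})$. Let $U$ be the operator divided by this supremum. Then $\|U\|\leq1$ on $L^2(\Hy)$ and on $L^2(M)$. The spectral theorem gives, with an absolute implied constant,
\begin{equation}\label{almost}
\|Uu-u\|\ \lesssim\ T^{-1/2}\|u\|+T^{-1}\|(\Delta-1/4-T^2)u\|.
\end{equation}

Choose $\vartheta\in C_c^\infty(-1,1)$ with $\vartheta\geq0$, $\vartheta=1$ near $0$, and $\sum_{i\in\mathbb Z}\vartheta(\cdot-i)=1$. The \emph{letters} are the integers $0\leq i\leq\lceil S/L\rceil$, and we put
\[
\theta_i=\vartheta(\rho/L-i).
\]
These functions have uniformly bounded derivatives, and they sum to $1$ on $M_T$. For a \emph{word} $w=(w_1,\dots,w_l)$, let
\[
W_w=\theta_{w_l}U\cdots\theta_{w_2}U\,\theta_{w_1}U.
\]
The kernel of $U$ is supported where $|d(z,z')-L|\leq1/S$. So $W_w=0$ unless $|w_{j+1}-w_j|\leq3$ for all $j$, and we only consider such words. A unit speed ray $\gamma$ \emph{obeys} $w$ if $|\rho(\gamma(jL))-w_jL|\leq2L$ for $1\leq j\leq l$.

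\subsection{Plane waves}

Fix $z_0\in\Hy$. For $\xi\in\partial\Hy$, let $P(z,\xi)$ be the Poisson kernel normalised by $P(z_0,\xi)=1$, and put $E_{r,\xi}=P(\cdot,\xi)^{1/2+ir}$. Let $d\xi$ be the visual probability measure seen from $z_0$, and let $d\mu(r)=(2\pi)^{-1}r\tanh(\pi r)\,dr$. Helgason's inversion and Plancherel formulae \cite{He} state that, with $\widetilde F(r,\xi)=\langle F,E_{r,\xi}\rangle$,
\[
F=\int_0^\infty\!\!\int\widetilde F(r,\xi)E_{r,\xi}\,d\xi\,d\mu(r),\qquad\|F\|^2=\int_0^\infty\!\!\int|\widetilde F|^2\,d\xi\,d\mu.
\]

\begin{lma}[Plane wave lemma]\label{plane}
Suppose $\rho(z_0)\leq2S$, and let $\chi$ be a real function with bounded derivatives supported in $B(z_0,2)$. Let $w$ be a word of length $n_0$, and let $X$ be the set of $\xi$ such that the ray from $z_0$ to $\xi$ obeys $w$. If $f\in L^2(M)$, $\|f\|\leq1$ and $F=\chi\,W_w^*f$, then
\[
F=\int_{|r-T|\leq T^\eps}\int_X\widetilde F(r,\xi)E_{r,\xi}\,d\xi\,d\mu(r)
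\]
up to an error which is negligible in $L^2(\Hy)$. The same holds with $U^*$ in place of $U$ and $E_{-r,\xi}$ in place of $E_{r,\xi}$.
\end{lma}

\begin{proof}
The last statement follows from the first by complex conjugation. Put $\psi_0=\chi E_{r,\xi}$, so that $\widetilde F(r,\xi)=\langle f,\per W_w\psi_0\rangle$. The function $W_w\psi_0$ is supported in $B(z_0,S+3)$, on which the projection to $M$ is at most $T^{O(1)}$-to-one. It is therefore enough to show that $\|W_w\psi_0\|_{L^2(\Hy)}\lesssim_NT^{-N}(1+r)^{-N}$ outside the stated region.

Suppose $|r-T|>T^\eps$. Direct differentiation gives $\|(\Delta-1/4-r^2)^N\psi_0\|\lesssim(1+r)^N$. Thus the part of $\psi_0$ with spectral parameter further than $|r-T|/2$ from $r$ has norm $\lesssim_N|r-T|^{-N}$. On the remaining part, (\ref{decay}) bounds $U$ by $C_N(|r-T|/S)^{-N}$. This proves the required estimate.

Now suppose $|r-T|\leq T^\eps$ and $\xi\notin X$. Conjugate so that $z_0=i$ and $\xi=\infty$, and write $z=x+iy$. Then $\psi_0=\chi y^{1/2+ir}$. For $1\leq j\leq n_0$, let $0\leq\eta_j\leq1$ be a smooth function of $\log y$, with $k$th derivative $O(S^k)$, such that
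\[
\eta_j=0\ \text{ if }\ \log y\leq jL-2-\tfrac{3j}{S},\qquad\eta_j=1\ \text{ if }\ \log y\geq jL-2-\tfrac{3j-1}{S}.
\]
Define $\psi_j=\theta_{w_j}\eta_jU\psi_{j-1}$. Then $\eta_jU\psi_{j-1}$ is supported in
\[
\Omega_j=B(i,jL+3)\cap\{\log y\geq jL-5\}.
\]
On $\Omega_j$ we have $y\approx e^{jL}$ and $|x|\lesssim y$, and every point of $\Omega_j$ is within distance $20$ of $ie^{jL}$. Since the vertical ray does not obey $w$, some $\theta_{w_j}$ vanishes on $\Omega_j$, and so $\psi_{n_0}=0$. It remains to show that each $(1-\eta_j)U\psi_{j-1}$ is negligible.

The operators $D_1=\partial_x$ and $D_2=x\partial_x+y\partial_y-iT$ commute with $U$. On $\Omega_j$, the underlying vector fields are combinations of $y\partial_x$ and $y\partial_y$ whose coefficients have bounded derivatives. So $k$ of them, applied to $\theta_{w_j}\eta_j$, give $O(S^k)$ there. There are at most $S$ factors in $\psi_j$, and $\|U\|\leq1$. The Leibniz rule therefore gives
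\[
\|D_{i_1}\cdots D_{i_k}\psi_j\|\ \lesssim\ (S^2+T^\eps)^k\ \lesssim\ T^{k\eps}.
\]
Write $\psi_j=y^{iT}A_j$, and recall that $|x|+y\lesssim T^{1-\alpha/4}$ on its support. It follows that the derivatives of $A_j$ of order $k$ along $y\partial_x$ and $y\partial_y$ have $L^2$ norm $\lesssim T^{(1-\alpha/5)k}$.

The value $U\psi_{j-1}(z)$ is an oscillatory integral in $z'=x'+iy'$ with phase $T\Phi$, where $\Phi(z')=d(z,z')+\log y'$. If $\eta_j(z)\neq1$, then on the support of the integrand
\[
\log(y/y')\ \leq\ L-2/S\ \leq\ d(z,z')-1/S.
\]
Let $\phi$ be the angle at $z'$ between the upward direction and the direction of $z$. Writing $d=d(z,z')$, we have $y'/y=\cosh d-\cos\phi\,\sinh d$. Hence $\phi^2\gtrsim1/S$, and so $|\nabla\Phi|\gtrsim S^{-1/2}$. Each integration by parts in $z'$ now gains a factor $\lesssim ST^{-\alpha/5}$, which completes the proof.
\end{proof}

\subsection{Words which stay in the cusps}

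Let $R$ be a large absolute constant, to be fixed in Section \ref{schedules}. A letter $i$ is \emph{damped} if $iL\leq R+30L$. A word of length $n$ is \emph{light} if at most $\alpha n/20$ of its entries are damped.

\begin{prop}\label{light}
Every light word $w$ satisfies $\|W_w\|_{L^2(M)\to L^2(M)}\lesssim T^{-\alpha/6}$.
\end{prop}

The proof occupies the rest of this subsection. Since all factors of $W_w$ are contractions, it is enough to bound any product of consecutive factors. We call an index $j$ \emph{shallow} if $w_j\leq10$.

\subsubsection{Finding shallow indices}

Suppose that a block $w'=(w_{j+1},\dots,w_{j+n_0})$, with $j\geq1$, is obeyed by no ray. The support of $\theta_{w_j}$ is covered by the projections of $\lesssim1$ unit balls. Lemma \ref{plane}, with $X=\emptyset$, then shows that $\theta_{w_j}W_{w'}^*$ is negligible, and hence so is $W_w$. We may therefore assume that every such block is obeyed by some ray.

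Let $q=\lfloor(n_0-1)/2\rfloor$. We claim that, after the first index, any $6q+1$ consecutive indices include a shallow one. If not, divide them into six stretches of $q$ steps. Call a stretch \emph{rising} if the letter increases by at least $q-5$ across it, and \emph{falling} if it decreases by at least $q-5$. A ray obeying two consecutive stretches remains in one horoball, so the first stretch is rising or the second is falling.

Since $3(q-5)>\lceil S/L\rceil$, three consecutive stretches can be neither all rising nor all falling. So one of the first three is not rising. But then the next three are all falling, which is a contradiction. This proves the claim.

In particular, we may fix a shallow index $j_0$ with $2S\leq j_0L\leq5S$.

\subsubsection{From words to schedules}\label{schedules}

Let $j$ be shallow and let $z_0$ lie in the support of $\theta_{w_j}$. Let $X$ be the set of directions from $z_0$ obeying the $n_0$ letters after $j$, or the $n_0$ letters before $j$ read backwards. Conjugate so that $z_0=i$. We show that the points of $X\cap[-10,10]$ all follow one $R$-schedule, with an absolute tolerance $Q$.

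For such a point $\xi$, put $\rho_\xi(t)=\rho(\xi+ie^{-t})$. The ray $\xi+ie^{-t}$ stays within distance $5$ of the ray from $z_0$ to $\xi$. Hence any two of the functions $\rho_\xi$ differ by at most $6L$ on $[0,n_0L]$, and $\rho_\xi(0)<20L$.

Fix one point $\xi_0$. Let $(a_i,b_i)$ be the components of $\{t\in(0,n_0L):\rho_{\xi_0}(t)>20L\}$ on which $\rho_{\xi_0}$ reaches $R+20L$. Let $m_i$ be the point of $[a_i,b_i]$ where $\rho_{\xi_0}$ is largest. Then $\ell_i\geq R$, and each component except possibly the last is symmetric about $m_i$. Every other time in $[0,n_0L]$ is within $L/2$ of a time $kL$ whose letter is damped. So the free time has measure at most
\[
\alpha nL/20+(S-n_0L)\ \leq\ \alpha S,
\]
and we have an $R$-schedule.

For any other $\xi$, the function $\rho_\xi$ is positive on $[a_i,b_i]$, so its ray lies in a single horoball $H_p$ during this time. Moreover $\rho_\xi(a_i)=O(L)$, $\rho_\xi(m_i)=\ell_i+O(L)$, and $\rho_\xi(b_i)=O(L)$ if $i<k$. Now (\ref{tent}) gives (\ref{follow}) with an absolute $Q$.

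We enlarge $Q$ so that $1/Q$ is smaller than the absolute separation constant appearing in the next step. We then fix $R$ so that Theorem \ref{fup} and (\ref{volume}) apply. After rotating about $z_0$, the bound (\ref{volume}) shows that the whole of $X$ has visual measure
\begin{equation}\label{visual}
\int_Xd\xi\ \lesssim\ T^{-1/2+\alpha}.
\end{equation}

For a shallow index $j$, write
\[
W_j^+=\theta_{w_{j+n_0}}U\cdots\theta_{w_{j+1}}U,\qquad W_j^-=U\theta_{w_{j-1}}U\cdots U\theta_{w_{j-n_0}}.
\]
We also write $\theta_{w_j}$ as a sum of $\lesssim1$ functions $\per\chi$, where each $\chi$ is smooth and supported in a unit ball centred in the support of $\theta_{w_j}$. For each $\chi$, let $\chi'$ be a cut-off which equals $1$ on that ball and is supported in its double.

\subsubsection{Short excursions}

Suppose that $w_jL<0.4S$ for all $j_0\leq j\leq j_0+n_0$. We estimate $W_{j_0}^+\theta_{w_{j_0}}W_{j_0}^-$. Given unit vectors $f_\pm\in L^2(M)$, it suffices to bound $\langle F_-,F_+\rangle_{L^2(\Hy)}$, where
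\[
F_-=\chi\,W_{j_0}^-f_-,\qquad F_+=\chi'\,(W_{j_0}^+)^*f_+.
\]
Note that $\|F_\pm\|\lesssim1$, because $j_0$ is shallow.

Let $X$ and $Y$ be the sets of directions obeying the future and the past of $j_0$, respectively. By Lemma \ref{plane}, we may expand $F_+$ in the waves $E_{r,\xi}$ with $\xi\in X$, and $F_-$ in the waves $E_{-r',\xi'}$ with $\xi'\in Y$. Here $|r-T|,|r'-T|\leq T^\eps$. Let $\chi''$ be a cut-off which equals $1$ on $B(z_0,2)$ and is supported in $B(z_0,3)$. Then $\langle F_-,F_+\rangle$ becomes a bilinear form with kernel
\[
G(\xi,\xi')=\int\chi''(z)\,P(z,\xi)^{1/2-ir}P(z,\xi')^{1/2-ir'}\,d\mathrm{vol}(z).
\]

Divide $\partial\Hy$ into arcs of small absolute size and consider one pair of arcs. If no geodesic joining them meets $B(z_0,4)$, then the gradient of $\log P(z,\xi)P(z,\xi')$ is bounded below on the support of $\chi''$, and $G$ is negligible. Otherwise, we conjugate so that $z_0=i$ and both arcs lie in $[-10,10]$. They are then separated by an absolute constant, and
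\[
P(z,\xi)P(z,\xi')=\frac{(1+\xi^2)(1+\xi'^2)}{|\xi-\xi'|^2\cosh^2\delta},
\]
where $\delta$ is the signed distance from $z$ to the geodesic joining $\xi'$ to $\xi$.

Use Fermi coordinates about this geodesic. The phase $2T\log\cosh\delta$ has a single critical point, which is non-degenerate, and each derivative of the remaining amplitude costs at most $T^\eps$. By van der Corput's lemma for integrals, $G$ equals $|\xi-\xi'|^{2iT}$, times unimodular functions of $\xi$ and of $\xi'$, times a function with $C^4$ norm $\lesssim T^{-1/2+5\eps}$.

The schedule of $X$ has $\ell_i\leq0.4S+O(L)\leq0.41S$. After separating variables, Theorem \ref{fup} therefore bounds the norm of $G$, as a kernel on $X\times Y$, by $CT^{-1+5\eps-\alpha/4}$. The range of $r$ has $\mu$-measure $\lesssim T^{1+\eps}$. By the Cauchy--Schwarz inequality and the Plancherel formula,
\[
|\langle F_-,F_+\rangle|\ \lesssim\ T^{6\eps-\alpha/4}\ \leq\ T^{-\alpha/6}.
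\]

\subsubsection{A long excursion}\label{tall}

It remains to consider the case where $w_{j_*}L\geq0.4S$ for some $j_0\leq j_*\leq j_0+n_0$. Let $j_1<j_*<j_2$ be the nearest shallow indices on either side. Then $j_1\geq j_0$ and $j_2+n_0\leq n$. We estimate
\[
W_{j_2}^+\,\theta_{w_{j_2}}\,W_0\,\theta_{w_{j_1}}\,W_{j_1}^-,\qquad\text{where}\quad W_0=U\theta_{w_{j_2-1}}U\cdots\theta_{w_{j_1+1}}U.
\]
Let $\chi_1,\chi_2$ be cut-offs belonging to $j_1,j_2$, with centres $z_1,z_2$. As before, expand $\chi_1W_{j_1}^-f_-$ and $\chi_2(W_{j_2}^+)^*f_+$ using Lemma \ref{plane}. By (\ref{visual}) and the Cauchy--Schwarz inequality, the coefficients in each expansion have $L^1(d\xi\,d\mu)$ norm $\lesssim T^{1/4+(\alpha+\eps)/2}$. It is therefore enough to prove
\begin{equation}\label{crossing}
|\langle W_0\per\psi_1,\per\psi_2\rangle|\ \lesssim\ T^{-0.52},
\end{equation}
where $\psi_1=\chi_1'E_{-r,\xi_1}$ and $\psi_2=\chi_2'E_{r',\xi_2}$. Here $|r-T|,|r'-T|\leq T^\eps$, the direction $\xi_1$ obeys the past of $j_1$, and $\xi_2$ obeys the future of $j_2$.

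We have $w_{j_1},w_{j_2}\geq8$, and all the letters in between are at least $11$. So $W_0\psi_1$ is supported in the horoball containing $z_1$. Conjugate so that this horoball is $\{y>1\}$, with stabiliser generated by $z\mapsto z+1$. Unless the left side of (\ref{crossing}) vanishes, we may assume that $z_2$ also lies in this horoball. We may take $z_1$ and $z_2$ to have real parts in $[0,1]$.

The points $\xi_1,\xi_2$ are bounded. To see this, take a ray obeying the letters from $j_1-5$ to $j_1+30$. It stays in one horoball from step $j_1$ onwards. Its depth is between $6L$ and $12L$ at step $j_1$, and at least $9L$ at step $j_1+30$. Hence it is ascending at step $j_1$, at least $13L$ before its deepest point. Its depth at step $j_1-5$ is therefore at most $7L+1$, and so $w_{j_1-5}\leq9$. On the other hand, $\rho(z_1)\geq7L$. If $|\xi_1|$ were very large, the ray from $z_1$ to $\xi_1$ would have depth greater than $11L$ at time $5L$, and would not obey this letter. The argument for $\xi_2$ is symmetric.

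In $W_0\psi_1$ we may now treat each $\theta_i$ as a function of $y$ alone. Write $\widehat\psi(\tau,y)=\int\psi(x+iy)e^{-2\pi i\tau x}dx$. By Poisson summation,
\[
\langle W_0\per\psi_1,\per\psi_2\rangle=\sum_{\tau\in\mathbb Z}c(\tau),\qquad c(\tau)=\int_0^\infty\widehat{W_0\psi_1}(\tau,y)\,\overline{\widehat{\psi_2}(\tau,y)}\,\frac{dy}{y^2}.
\]
For each real $\tau$, the operator $U$ acts on $\widehat\psi(\tau,\cdot)$ as a contraction of $L^2(dy/y^2)$. This holds for almost all $\tau$ by Plancherel's theorem, and for all $\tau$ by continuity of the kernel.

\emph{Large frequencies.} In the factor $\theta_{w_{j_*}}U$, both points have height $\gtrsim T^{0.4}$. So each $x$-derivative of its kernel costs $\lesssim T^{0.6}$. Hence $|c(\tau)|\lesssim_NT^{O(1)}(T^{0.6}/|\tau|)^N$, and the frequencies $|\tau|>T^{0.61}$ make a negligible contribution.

\emph{Small frequencies.} Let $|\tau|\leq T^{0.61}$. Translate $\psi_1$ and $\psi_2$ separately so that $\xi_1=\xi_2=0$. This replaces $c(\tau)$ by a function $c_0(\tau)$ with $c(\tau)=e^{2\pi i\lambda\tau}c_0(\tau)$ for some real $\lambda$. Up to bounded constants, we now have
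\[
\psi_1=\chi_1'\,(y/|z|^2)^{1/2-ir},\qquad\psi_2=\chi_2'\,(y/|z|^2)^{1/2+ir'},
\]
where the translated cut-offs are supported in a fixed compact subset of $\Hy$. The phase of the integral defining $\widehat{\psi_1}$ is $r\log(x^2+y^2)-2\pi\tau x$. Its second derivative is $\gtrsim T$ where $|x|\leq y/2$, and its first derivative has size $\gtrsim T$ elsewhere on the support. Thus $|\widehat{\psi_1}|\lesssim T^{-1/2}$, and likewise $|\widehat{\psi_2}|\lesssim T^{-1/2}$. It follows that
\begin{equation}\label{cbound}
|c_0(\tau)|\ \lesssim\ 1/T.
\end{equation}
This bound is unaffected if a cut-off, or one of the functions $\theta_i$, is replaced by one of its derivatives.

Let $D=x\partial_x+y\partial_y$, which commutes with $U$. The function $y/|z|^2$ is homogeneous of degree $-1$. So, apart from $O(S)$ terms of the kind just described, $DW_0\psi_1$ equals $irW_0\psi_1$ and $D\psi_2$ equals $-ir'\psi_2$. Using $\widehat{D\psi}=(y\partial_y-\tau\partial_\tau-1)\widehat\psi$ and integrating by parts in $y$, we obtain
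\[
\tau c_0'(\tau)=-i(r+r')\,c_0(\tau)+O(S/T).
\]
Hence, for $\tau\neq0$,
\[
c(\tau)=e^{2\pi i\lambda\tau}\,|\tau|^{-i(r+r')}\,c_1(\tau),\qquad|c_1(\tau)|+|\tau c_1'(\tau)|\ \lesssim\ S/T.
\]
On a dyadic range $|\tau|\approx N\leq T^{0.61}$, the phase has third derivative of size $\approx T/N^3$. By Lemma \ref{vdc}(3) and partial summation, this range contributes
\[
\lesssim\ \frac ST\big(N^{1/2}T^{1/6}+NT^{-1/6}\big)\ \lesssim\ S\,T^{-0.528}.
\]
Summing over the $O(S)$ ranges, and using (\ref{cbound}) for $\tau=0$, proves (\ref{crossing}). Thus $\|W_w\|\lesssim T^{1/2+\alpha+\eps-0.52}\leq T^{-\alpha/6}$, and the proof of Proposition \ref{light} is complete. \qed

\subsection{Damping and the three circles theorem}

We now prove Theorem \ref{quasi}, with $h_0=e^{R+31L}$. The damped functions $\theta_i$ are supported in $M_{h_0}$. For $|\zeta|\leq1$, define
\[
V(\zeta)=\Big(\zeta\sum_{i\text{ damped}}\theta_i+\sum_{i\text{ not damped}}\theta_i\Big)U.
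\]
Then $\|V(\zeta)\|\leq1$, and
\[
V(\zeta)^n=\sum_w\zeta^{\nu(w)}W_w,
\]
where $\nu(w)$ is the number of damped entries of $w$. The sum is over at most $S7^n$ words of length $n$.

Let $\zeta_0=(7e^2)^{-20/\alpha}$ and suppose $|\zeta|=\zeta_0$. The words which are not light contribute at most $S7^n\zeta_0^{\alpha n/20}=Se^{-2n}$. By Proposition \ref{light}, the light words contribute $\lesssim S7^nT^{-\alpha/6}$. This is also $\lesssim Se^{-2n}$, because $10\log(7e^2)/L<\alpha/6$. So for large $T$,
\[
\|V(\zeta)^n\|\leq e^{-n}\quad\text{if }|\zeta|=\zeta_0,\qquad\qquad\|V(\zeta)^n\|\leq1\quad\text{if }|\zeta|=1.
\]
Apply Hadamard's three circles theorem to the matrix coefficients of the polynomial $V(\zeta)^n$. At $\zeta_1=\zeta_0^{1/n}$ it gives $\|V(\zeta_1)^n\|\leq1/e$. Moreover,
\[
n(1-\zeta_1)\ \leq\ \log(1/\zeta_0)\ \leq\ 8\cdot10^6.
\]
Since $V(\zeta_1)$ is a contraction, it follows that
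\begin{align*}
(1-1/e)\|u\|\ &\leq\ \|V(\zeta_1)^nu-u\|\ \leq\ n\|V(\zeta_1)u-u\|\\
&\leq\ 8\cdot10^6\,\|u\|_{L^2(M_{h_0})}+n\|u\|_{L^2(M\setminus M_T)}+n\|Uu-u\|.
\end{align*}
We insert (\ref{almost}) and absorb the term $O(nT^{-1/2}\|u\|)$ into the left side. This proves Theorem \ref{quasi}. \qed

\subsection{Cusp forms}

Finally, let $u$ be an eigenfunction as in Theorem \ref{main}. Let $\phi$ be a function of $\rho$, with bounded gradient, which vanishes on $M_{T/2}$ and equals $1$ outside $M_T$. The eigenvalue equation gives
\[
\|\nabla(\phi u)\|^2=(1/4+T^2)\|\phi u\|^2+\|u\nabla\phi\|^2.
\]
On the other hand, $\phi u$ has mean zero on closed horocycles and is supported where $y\geq T/2$ in the cusps. By Wirtinger's inequality,
\[
\|\nabla(\phi u)\|^2\ \geq\ \|y\partial_x(\phi u)\|^2\ \geq\ \pi^2T^2\|\phi u\|^2.
\]
Hence $\|u\|_{L^2(M\setminus M_T)}\lesssim\|u\|/T$. For large $T$, the error term in Theorem \ref{quasi} is therefore at most $\|u\|/2$, and Theorem \ref{main} follows. \qed

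\end{document}
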